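\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\dett}{{\det}_2}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator*{\Res}{Res}
\allowdisplaybreaks

\title[Asymptotic Stability of KP-II Multi-Line Solitons]{Rank-One Determinant Flows and Asymptotic Stability of KP-II Multi-Line Solitons}
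\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every regular multi-line soliton of the Kadomtsev--Petviashvili II (KP-II) equation is asymptotically stable under smooth, compactly supported perturbations of arbitrary size. As $t\to\infty$, and uniformly over the plane, the solution is locally the original soliton with a bounded shift of at most three of its phases. The proof has three parts: (i) a Fredholm determinant formula for the perturbed solution, whose kernel has a rank-one derivative; (ii) uniform bounds on this kernel, in which total positivity rules out exponential growth; and (iii) a reduction of every long-time limit to a determinant of size at most three.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Kadomtsev and Petviashvili \cite{KP70} derived their equation in 1970 to decide whether a Korteweg--de Vries soliton survives a transverse disturbance. We write the KP-II equation as
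\begin{equation}\label{KP}
\partial_tu+\tfrac12u\,\partial_ru+\tfrac1{12}\partial_r^3u+\tfrac14\partial_r^{-1}\partial_x^2u=0,\qquad \partial_r^{-1}=-\int_r^\infty .
\end{equation}
Besides the straight line soliton, it has a large family of exact solutions whose crests form webs of crossing and merging lines. The regular ones are parametrized by the totally nonnegative Grassmannian, and their geometry is known in great detail \cite{CK09,KW13,KW14}.

Their stability is much less understood. For a single line and small perturbations, it was proved by Mizumachi and Tzvetkov \cite{MT12} in the transversely periodic case and by Mizumachi \cite{Miz15} in the plane. A localized perturbation leaves a phase shift on an expanding piece of the line \cite{Miz19}, so asymptotic stability can only hold up to local changes of phase. For several lines, Mizumachi \cite{Miz24} proved the linear stability of elastic two-line solitons. Wu \cite{Wu25}, building on work of Boiti, Pempinelli and Pogrebkov \cite{BPP11}, constructed an inverse scattering transform for small perturbations of totally positive solitons and deduced that they stay small in $L^\infty$. When no soliton is present, Chen \cite{Che26} proved scattering for large localized data. To our knowledge, nonlinear asymptotic stability has not been established for any web with more than one line.

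Two recent advances come from random growth. Rodriguez \cite{Rod25} derived bilinear equations for KPZ models from one structural property of their Fredholm kernels: the derivative in the height variable has rank one, and its two factors obey linear flows (for earlier determinant solutions of KP, see \cite{Pop89,QR22}). Quastel and Rodriguez \cite{QRo26} then solved \eqref{KP}, for data decaying in only one direction, by a path integral over the Airy line ensemble. Their class contains perturbed webs, which raises the question of what these solutions look like at large times.

We answer this question for all regular webs and all smooth compactly supported perturbations. The method is to carry the rank-one mechanism of \cite{Rod25} over to a soliton background. The kernel describing the perturbation and a finite matrix describing the soliton turn out to obey the same rank-one flows, and at large times the first is governed by the second.

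\subsection{Main Results}
Fix real numbers $p_1<\dots<p_M$ and an $N\times M$ matrix $A$ of rank $N\ge1$ whose maximal minors $\Delta_I(A)$ are all nonnegative. With $Z=(t,x,r)$, put
\begin{equation}\label{tau}
E_k(Z)=e^{kr+k^2x-k^3t/3},\qquad
\tau_I=\Delta_I(A)\prod_{\substack{i,j\in I\\ i<j}}(p_j-p_i)\prod_{i\in I}E_{p_i},\qquad \tau_A=\sum_{|I|=N}\tau_I .
\end{equation}
The multi-line soliton is $u_A=2\partial_r^2\log\tau_A$. We assume neither genericity of the $p_j$ nor irreducibility of $A$. For $\theta\in\R^M$, the matrix $A^\theta=A\operatorname{diag}(e^{\theta_1},\dots,e^{\theta_M})$ gives the same soliton with shifted phases.

Let $\Omega\subset\R^2$ be a closed square, let $v\in C_c^\infty(\R^2)$ be real and supported in $\Omega$, and write $\|v\|$ for its supremum norm. Throughout, $u$ is the solution of \eqref{KP} with
\[
u(0)=u_A(0)+v,
\]
as provided by \cite{QRo26} (see Thm.~\ref{QR}). The constants $C$ and $t_0$ below depend only on $A$, $p$ and $\Omega$.

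\begin{theorem}[\textbf{Asymptotic Stability}]\label{main}
Let $\Theta=C(\|v\|+\|v\|^2)$. For every $\rho>0$,
\begin{equation}
\lim_{t\to\infty}\ \sup_{z\in\R^2}\ \inf_{|\theta|_\infty\le\Theta}\ \bigl\|u(t)-u_{A^\theta}(t)\bigr\|_{L^\infty(B(z,\rho))}=0 .
\end{equation}
The infimum may be restricted to vectors $\theta$ with at most three nonzero entries.
\end{theorem}

Since the totally nonnegative Grassmannian is compact, this identifies all local limits of $u$.

\begin{corollary}[\textbf{Soliton Resolution}]
Let $Z_n=(t_n,x_n,r_n)$ with $t_n\to\infty$. Along a subsequence there are a totally nonnegative matrix $B$ and a vector $|\theta|_\infty\le\Theta$ such that, locally uniformly on $\R^2$,
\[
u_A(t_n,x_n+\cdot,r_n+\cdot)\to u_B(0,\cdot,\cdot),\qquad u(t_n,x_n+\cdot,r_n+\cdot)\to u_{B^\theta}(0,\cdot,\cdot).
\]
In particular, no localized perturbation of this kind creates or destroys a line of the web.
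\end{corollary}

Next, we give bounds at finite times. Put $\xi=x/t$, $\mu=\xi^2+r/t$ and $L=2+\max_j|p_j|$. We cover the plane by a dispersive region and a soliton region,
\begin{equation}
\DD_1=\{|\xi|\ge L\}\cup\{\mu\le 2t^{-2/3}\},\qquad \DD_2=\{|\xi|\le L+1,\ \mu\ge t^{-2/3}\}.
\end{equation}

\begin{theorem}[\textbf{Uniform Bounds}]\label{bounds}
Let $C_v=C\|v\|e^{C\|v\|^2}$. For $t\ge t_0$,
\[
|u-u_A|\le C_v\quad\text{on }\R^2,\qquad\qquad |u-u_A|\le C_v\,t^{-1/3}\quad\text{on }\DD_1 .
\]
\end{theorem}

Both theorems rest on an exact formula. The kernel $K_Z=K_Z^+-G$ and the functions $\psi_Z,\phi_Z$ appearing in it are explicit contour integrals that do not depend on $v$; see \eqref{defs}.

\begin{theorem}[\textbf{Fredholm Determinant Formula}]\label{formula}
For all $t>0$ we have $u=u_A+2\partial_r^2\log F$, where
\begin{equation}\label{F}
F(Z)=\exp\Bigl(\int_\Omega v(z)K_Z^+(z,z)\,dz\Bigr)\,\dett(I+vK_Z)_{L^2(\Omega)} .
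\end{equation}
Moreover, $\partial_rK_Z=-\psi_Z\otimes\phi_Z$ and $\dett(I+vK_Z)\ge1$.
\end{theorem}

\begin{remark}
The lower bound on $\dett$ is what removes any smallness assumption on $v$. We do not treat perturbations without compact support, and we do not prove a rate of convergence in $\DD_2$.
\end{remark}

\subsection{Outline}
Section \ref{sec2} constructs the kernel and proves Thm.~\ref{formula}. Section \ref{sec3} estimates the kernel in the two regions and proves Thm.~\ref{bounds}. Section \ref{sec4} computes the long-time limits and proves Thm.~\ref{main}. Appendix \ref{appA} collects the determinant identities and Airy estimates that we use.

\subsection{Preliminaries and Conventions}
\paragraph{Operators and Contours}
We write $\langle f,h\rangle=\int fh$ and $(f\otimes h)(z,z')=f(z)h(z')$. The Hilbert--Schmidt norm is $\|\cdot\|_2$ and the regularized determinant is $\dett$. The symbol $\int_{(c)}$ means $\frac1{2\pi i}\int_{c-i\infty}^{c+i\infty}$. Points $z=(y,s)$ of the initial plane are identified with $(0,y,s)$. We call the $p_j$ \emph{poles}. The constants in $\lesssim$ and $O(\cdot)$ depend only on $A,p,\Omega$ unless we say otherwise.

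\paragraph{Matroids}
A \emph{basis} is a set $I$ with $\Delta_I(A)\ne0$. The minimal supports of nonzero vectors in $\ker A$ are \emph{circuits}, and those in the row space $\row A$ are \emph{cocircuits}. We use Gale's theorem \cite{Gal68}: if a basis minimizes the sum of given weights, then its sorted weights are, entry by entry, at most those of any other basis.

\section{Fredholm Determinant Solutions on a Soliton Background}\label{sec2}

\subsection{Wave Functions}
Let $\pi_Z(I)=\tau_I/\tau_A$, which is a probability distribution on bases, and let $P_I(k)=\prod_{i\in I}(k-p_i)$. Then $u_A$ is twice the variance of $\sum_{i\in I}p_i$ under $\pi_Z$, so it is bounded and nonnegative. A single basis dominates as $r\to+\infty$, and likewise as $r\to-\infty$. Hence there are $b,\delta>0$ such that, locally uniformly in $t$,
\begin{equation}\label{decay}
|\partial_x^j\partial_r^ku_A|\le C_{jk}\,e^{b|x|-\delta|r|}.
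\end{equation}
Define
\begin{gather*}
\Psi(k;Z)=E_k\sum_I\pi_Z(I)P_I(k),\qquad \Psi^*(k;Z)=\frac1{E_k}\sum_I\frac{\pi_Z(I)}{P_I(k)},\\
\CC(k,l;Z)=\frac{E_l}{(k-l)E_k}\sum_I\pi_Z(I)\frac{P_I(l)}{P_I(k)} .
\end{gather*}
The first two are the classical Baker--Akhiezer functions of $\tau_A$ (see \cite{Dic03,BPP11}), and they satisfy
\begin{equation}\label{heat}
\partial_x\Psi=(\partial_r^2+u_A)\Psi,\qquad-\partial_x\Psi^*=(\partial_r^2+u_A)\Psi^* .
\end{equation}
We also put
\[
\alpha_i=\Res_{k=p_i}\Psi^*(k),\qquad\beta_j=\Psi(p_j),\qquad\Pi_i(l)=-\Res_{k=p_i}\CC(k,l),\qquad\Pi_{ji}=\Pi_i(p_j).
\]
Directly from the definitions,
\begin{equation}\label{sizes}
|\alpha_i|\lesssim 1/E_{p_i},\qquad|\beta_j|\lesssim E_{p_j},\qquad|\Pi_i(l)|\lesssim(1+|l|)^{N-1}|E_l|/E_{p_i}.
\end{equation}
The next lemma is standard in Sato theory. We include a proof in the form we need.

\begin{lemma}[\textbf{Soliton Flows}]\label{sato}
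\leavevmode
\begin{enumerate}[(i)]
\item The vectors $\alpha$ and $(\Pi_i(l))_i$ lie in $\row A$, and $\beta$ and $(\CC(k,p_j))_j$ lie in $\ker A$. Also $A\Pi=A$ and $\Res_{k=p_i}\CC(k,p_j)=\delta_{ij}-\Pi_{ji}$.
\item For every $M\times M$ matrix $Y$, $\ \tau_A\det(I+\Pi Y)=\tau_{A(I+Y)}$.
\item $\partial_r\CC(k,l)=-\Psi^*(k)\Psi(l)$ and $\partial_x\CC(k,l)=\partial_r\Psi^*(k)\,\Psi(l)-\Psi^*(k)\,\partial_r\Psi(l)$. In particular,
\begin{equation}\label{Piflow}
\partial_r\Pi_{ji}=\alpha_i\beta_j,\qquad\partial_x\Pi_{ji}=\alpha_i\,\partial_r\beta_j-\partial_r\alpha_i\,\beta_j .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V(l)=E_l\,(1,l,\dots,l^{N-1})$, let $V$ be the $M\times N$ matrix with rows $V(p_j)$, and let $W=AV$. By Cauchy--Binet, $\tau_A=\det W$. Add $\epsilon V(l)$ to the $i$-th row of $V$ and differentiate $\log\det W$ at $\epsilon=0$. Computing this directly and by Cauchy--Binet gives
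\[
[V(l)W^{-1}A]_i=\frac{E_l}{E_{p_i}}\sum_{I\ni i}\pi_Z(I)\frac{P_{I\setminus i}(l)}{P_{I\setminus i}(p_i)}=\Pi_i(l).
\]
Thus $\Pi=VW^{-1}A$, which gives (ii) and $A\Pi=A$. The coefficient of $E_ll^{N-1}$ shows that $\alpha=e_N^{\mathsf T}W^{-1}A$.

By Cauchy--Binet again, $\Psi(k)=\mathsf DE_k$, where $\mathsf D$ is the monic differential operator in $r$ of order $N$ that annihilates the entries of the first column of $W$. Hence $A\beta=0$. The residues of $\CC(k,p_j)$ are read off from its definition. The function $E_k\CC(k,p_j)$ is rational in $k$, has simple poles and vanishes at infinity. So $A(I-\Pi)=0$ shows that $(\CC(k,p_j))_j\in\ker A$.

If $\mathsf M$ is the companion matrix of $\mathsf D$, then $\partial_rV(l)=V(l)\mathsf M+\Psi(l)e_N^{\mathsf T}$ and $\partial_rW=W\mathsf M$. Therefore $\partial_r\Pi_i(l)=\Psi(l)\alpha_i$. It follows that $E_k(\partial_r\CC+\Psi^*\Psi)$ is a rational function of $k$ with no poles that vanishes at infinity, so it is zero. By \eqref{heat}, the two sides of the formula for $\partial_x\CC$ differ by a function independent of $r$. For $\operatorname{Re}k>\operatorname{Re}l$ both sides vanish as $r\to\infty$, so they agree for all $k,l$.
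\end{proof}

By (i), $\sum_j\alpha_j(Z)\beta_j(Z')=0$ for all $Z,Z'$. In other words, the residues of $\Psi^*(k;Z)\Psi(k;Z')$ add up to zero. We will use this repeatedly.

\subsection{The Kernel}
Fix $Z$ with $t>0$. For $z=(y,s)$, define
\[
S_z(k)=\log\frac{E_k(z)}{E_k(Z)}=\frac{tk^3}3-(x-y)k^2-(r-s)k,\qquad\xi_z=\frac{x-y}t,\qquad q_z=r-s+\frac{(x-y)^2}t .
\]
Put $S=S_{(0,0)}$ and $g(z)=e^{S_z(\xi_z)}$. Then
\begin{equation}\label{phase}
e^{S_z(\xi_z+\kappa)}=g(z)\,e^{t\kappa^3/3-q_z\kappa},\qquad|e^{S_z(c+i\eta)}|=e^{S_z(c)-t(c-\xi_z)\eta^2}.
\end{equation}
For $c>\max(\xi_z,p_M)$ and $c'<\min(\xi_{z'},p_1)$, set
\begin{equation}\label{defs}
\begin{gathered}
\psi_Z(z)=\int_{(c)}\Psi^*(k;Z)\Psi(k;z)\,dk,\qquad\phi_Z(z')=\int_{(c')}\Psi(l;Z)\Psi^*(l;z')\,dl,\\
K_Z^+(z,z')=\int_{(c)}\int_{(c')}\CC(k,l;Z)\Psi(k;z)\Psi^*(l;z')\,dl\,dk,\\
G(z,z')=1_{y>y'}\int_{(c)}\Psi(k;z)\Psi^*(k;z')\,dk,\qquad K_Z=K_Z^+-G .
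\end{gathered}
\end{equation}
Lem.~\ref{sato}(iii) gives the rank-one flows
\begin{equation}\label{Kflow}
\partial_rK=-\psi\otimes\phi,\qquad\partial_xK=\partial_r\psi\otimes\phi-\psi\otimes\partial_r\phi .
\end{equation}
Up to a sign, these are the same as \eqref{Piflow}.

A superscript $0$ denotes the same objects without the soliton, that is, with $P_I\equiv1$. Thus $G^0$ is the heat kernel. By \eqref{heat} and the vanishing of the total residue, $G$ is the forward fundamental solution of $\partial_y-\partial_s^2-u_A$. By Duhamel's formula, $G-G^0$ is continuous and is $O((y-y')_+G^0)$ for bounded $y-y'$.

With $\sa(q)=t^{-1/3}\Ai(t^{-1/3}q)$, we have $\psi^0=g\,\sa(q_z)$ and $\phi^0=\sa(q_z)/g$. After conjugation, $K^0$ is the extended Airy kernel:
\begin{equation}\label{airy}
\frac{g(z')}{g(z)}K^0(z,z')=\pm\int_{\pm\lambda>0}e^{-|\lambda||y-y'|/t}\,\sa(q_z+\lambda)\,\sa(q_{z'}+\lambda)\,d\lambda,\qquad\pm=\operatorname{sgn}(y'-y).
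\end{equation}
In the coordinates $(y,q)$, conjugation by $g$ turns $\partial_y-\partial_s^2$ into $\partial_y+\sH$, where $\sH=-\partial_q^2+q/t$. For fixed $y,y'$, the kernel \eqref{airy} is $\pm e^{-|y-y'||\sH|}$ times a spectral projection of $\sH$.

\begin{lemma}[\textbf{Residue Expansion}]\label{residue}
Let $c>\xi_z$ and $c'<\xi_{z'}$ be distinct and different from the poles. Put $T=\{i:p_i>c\}$ and $T'=\{j:p_j<c'\}$, and let
\begin{alignat*}{2}
K_1&=\int_{(c)}\int_{(c')}\CC(k,l)\Psi(k;z)\Psi^*(l;z')\,dl\,dk,\quad&K_2&=-\sum_{i\in T}\beta_i(z)\int_{(c')}\Pi_i(l)\Psi^*(l;z')\,dl,\\
K_3&=-\sum_{j\in T'}\alpha_j(z')\int_{(c)}\CC(k,p_j)\Psi(k;z)\,dk,\quad&K_4&=\sum_{i\in T,\,j\in T'}\beta_i(z)\,\Pi_{ji}\,\alpha_j(z'),
\end{alignat*}
where $\CC$ and $\Pi$ are evaluated at $Z$. Put $K_5=\sum_{i\in T}\beta_i(z)\alpha_i(z')$.
\begin{enumerate}[(i)]
\item If $c>c'$, then $K^+=K_1+K_2+K_3+K_4$.
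\item If $c<c'$, which forces $y>y'$, then $K=K_1+K_2+K_3+K_4-K_5$.
\item In $K_2$ and $K_3$ the sets $T,T'$ may be replaced by their complements, at the cost of a sign. Also $K_4-K_5=\sum_{i\notin T,\,j\notin T'}\beta_i(z)\Pi_{ji}\alpha_j(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the residue theorem. For (ii), continue to move the $k$-line leftwards. The pole $k=l$ in $K_1$ contributes $\int_{(c')}\Psi(l;z)\Psi^*(l;z')\,dl$, which equals $G-\sum_{j\notin T'}\beta_j(z)\alpha_j(z')$. The term $\delta_{ij}$ in the residues of $\CC(k,p_j)$ contributes $-\sum_{j\in T\cap T'}\beta_j(z)\alpha_j(z')$. Since $T$ contains the complement of $T'$, these add up to $G-K_5$. Part (iii) follows from Lem.~\ref{sato}(i), which gives in particular $\sum_j\alpha_j(z')\Pi_{ji}=\alpha_i(z')$.
\end{proof}

\subsection{The Airy Path Integral}
Let $\bar{\mathcal A}$ be the stationary Airy line ensemble, and define
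\[
X_Z(f)=\sum_{i\ge1}\int_\R f\Bigl(y,\ r+\frac{(y-x)^2}t-t^{1/3}\bar{\mathcal A}_i(t^{-2/3}y)\Bigr)dy .
\]
We use the following results, in which the field of \cite{QRo26} is our $-u$.

\begin{theorem}[{\cite[Thms.~1.3--1.5]{QRo26}}]\label{QR}
\leavevmode
\begin{enumerate}[(i)]
\item Let $f\in C^5(\R^2)$ be bounded above, with $|\partial_x^j\partial_r^kf|\le Ce^{b|x|-\delta r}$ for $j+k\le5$ and some $C,b,\delta>0$. Then $0<\E e^{X_Z(f)}<\infty$. The function $2\partial_r^2\log\E e^{X_Z(f)}$ is a classical solution of \eqref{KP} for $t>0$, and it tends to $f$ in distributions as $t\downarrow0$.
\item If a classical solution $\tilde u$ obeys the bounds of (i) for $j+k\le3$, locally uniformly in time, then $\tilde u(t'+t)=2\partial_r^2\log\E e^{X_Z(\tilde u(t'))}$ for $t,t'>0$.
\item For real $f\in C_c^\infty(\R^2)$, $\ \E e^{X_Z(f)}=\det\bigl(I+(I-fG^0)^{-1}fK^{0,+}_Z\bigr)$.
\end{enumerate}
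\end{theorem}

We have rewritten the determinant of \cite{QRo26} in (iii) using Duhamel's formula and cyclicity. It is also shown there that a classical solution obeying such bounds uniformly down to $t=0$ coincides with the one in (i). By \eqref{decay}, part (i) applies to $u_A(0)+v$, and part (ii) applies to $u_A$ after a shift of time. Hence
\begin{equation}\label{ratio}
u=u_A+2\partial_r^2\log F,\qquad F=\frac{\E e^{X_Z(u_A(0)+v)}}{\E e^{X_Z(u_A(0))}} .
\end{equation}
By \eqref{mult}, part (iii) can be written as
\begin{equation}\label{compact}
\E e^{X_Z(f)}=\exp\Bigl(\int f(z)K^{0,+}(z,z)\,dz\Bigr)\dett(I+fK^0).
\end{equation}
This extends to complex multiples of $f$ by analyticity.

\begin{proof}[Proof of Thm.~\ref{formula}]
In this proof $Z$ is fixed, and the constants, including a small $\gamma>0$, may depend on it. We conjugate all kernels by $g$, use the coordinates $(y,q)$, and write $u_A$ for $u_A(0)$. Put $w=u_A^{1/2}$ and $w_n=\chi_nw$, where the $\chi_n$ are smooth compactly supported cutoffs increasing to $1$.

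\emph{Step 1: Removing the cutoff.} Let $\varrho=(x-y)^2/2t$. Where $q\le\varrho$, \eqref{decay} gives $w\lesssim e^{-\gamma y^2}$. The decay of $\Ai$ gives $\|1_{q>\varrho}1_{|\sH|<\varrho/2t}\|\lesssim e^{-\gamma\varrho}$. Therefore, on $L^2(dq)$,
\begin{equation}\label{wbound}
\|w(y,\cdot)\,e^{-\lambda|\sH|}\|\lesssim e^{-\gamma y^2}+e^{-\gamma\lambda y^2},\qquad\lambda>0.
\end{equation}
Splitting $e^{-|y-y'||\sH|}$ into two halves, we see that the norm of the $(y,y')$ block of $wK^0w$ is bounded by a function in $L^2(dy\,dy')$. By dominated convergence, $w_nK^0w_n\to wK^0w$ in operator norm. Combining \eqref{wbound} with Lem.~\ref{airylem}(i) in the same way, $1_\Omega K^0w_n$ and $w_nK^01_\Omega$ converge in Hilbert--Schmidt norm.

The compact operator $wK^0w$ does not have the eigenvalue $-1$. Otherwise there would be complex numbers $\vartheta_n\to1$ with $\dett(I+\vartheta_nw_nK^0w_n)=0$. Then $\E e^{\vartheta_nX(w_n^2)}=0$ by \eqref{compact}. Since $\E e^{2X(u_A)}<\infty$, dominated convergence would give $\E e^{X(u_A)}=0$, which is false.

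Let $K^{(n)}=K^0-K^0w_n(I+w_nK^0w_n)^{-1}w_nK^0$, and define $K^{(\infty)}$ in the same way with $w$. We have shown that $K^{(n)}-K^0\to K^{(\infty)}-K^0$ in trace norm on $L^2(\Omega)$. Now $I+(w_n^2+v)K^0=(I+vK^{(n)})(I+w_n^2K^0)$. So \eqref{compact} and \eqref{mult} give, after letting $n\to\infty$,
\begin{equation}\label{Finf}
F=\exp\Bigl(\int v(z)K^{0,+}(z,z)\,dz+\tr v(K^{(\infty)}-K^0)\Bigr)\dett(I+vK^{(\infty)}).
\end{equation}

\emph{Step 2: Growth of $K$.} Let $h$ be smooth and supported in $\Omega$, and let $f=Kh$. We claim that
\begin{equation}\label{growth}
|f(y,q)|\lesssim(1+q_-)^{3/2}e^{-q_+/2},\qquad f(y,q)\to0\quad\text{as }y\to+\infty.
\end{equation}
Apply Lem.~\ref{residue} with $c=\xi_z+\epsilon$. Here $\epsilon$ lies between $\frac12(1+q_-)^{-1}$ and $(1+q_-)^{-1}$, and is chosen so that the distance from $c$ to the poles is $\gtrsim\epsilon$. Take $c'<p_1$ fixed, so that $T'=\emptyset$. If $|c-c'|\ge1$, then \eqref{phase} shows that $K_1$ contributes $O(\epsilon^{-3/2}e^{-\epsilon q}/|c-c'|)$.

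For $y\ge y_0$ with $y_0$ large, we have $c<c'-1$, the set $T$ contains every index, and $K=K_1$. As $c'-c$ grows linearly in $y$, this proves \eqref{growth} for such $y$. For $y\le y_0$ we take $c'$ further left, so that $c>c'+1$ and $K=K_1+K_2-G$. The last two terms vanish unless $y$ is bounded, and $Gh$ has Gaussian decay in $q$. For bounded $y$ we have $\beta_i(z)/g(z)=O(e^{-(p_i-\xi_z)q})$. Summing $K_2$ over $T$ when $q>0$, and over its complement when $q\le0$, gives \eqref{growth}.

\emph{Step 3: Identification.} By \eqref{decay} and \eqref{growth}, $|wf|\lesssim e^{-\gamma(y^2+|q|)}$. By \eqref{heat}, $(\partial_y+\sH-u_A)f=-h$. Hence
\[
f_0=f-K^0h+K^0(u_Af)
\]
solves $(\partial_y+\sH)f_0=0$. The last two terms are bounded in $L^2(dq)$ and tend to zero there as $y\to\infty$. So $f_0$ is tempered and tends weakly to zero as $y\to+\infty$.

Apply the Airy transform in $q$ and the Fourier transform in $y$, both of which are automorphisms of the tempered distributions. The equation becomes $(i\nu-\lambda/t)\hat f_0=0$, so $\hat f_0$ is supported at the origin. Thus $f_0$ is a polynomial in $y$, and therefore $f_0=0$. Multiplying by $w$ gives $wf=(I+wK^0w)^{-1}wK^0h$, and so $f=K^{(\infty)}h$.

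We conclude that $K^{(\infty)}=K$ on $L^2(\Omega)$. The kernel $K-K^0$ is continuous and equals $K^+-K^{0,+}$ on the diagonal, so \eqref{Finf} becomes \eqref{F}.

Finally, by \eqref{ratio}, $F$ is the expectation of $e^{X(v)}$ under the probability measure with density proportional to $e^{X(u_A)}$. Replacing $v$ by $\vartheta v$ and differentiating at $\vartheta=0$ shows that $\int vK^+(z,z)\,dz$ is the mean of $X(v)$ under this measure. Jensen's inequality now gives $\dett(I+vK)\ge1$.
\end{proof}

Write $R=(I+vK)^{-1}$. By \eqref{mult}, $F=\det(I+(I-vG)^{-1}vK^+)$, and hence
\begin{equation}\label{incr}
F(Z')/F(Z)=\det\bigl(I+R_Zv(K_{Z'}-K_Z)\bigr).
\end{equation}
As in \cite{Rod25}, the rank-one flow \eqref{Kflow} reduces the derivatives of $\log F$ to a few inner products. We have $\partial_r\log F=-\langle\phi,Rv\psi\rangle$ and $\partial_rR=R(v\psi\otimes\phi)R$. Therefore, for any constant $\kappa$,
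\begin{equation}\label{second}
\tfrac12(u-u_A)=-\langle\phi,Rv(\partial_r+\kappa)\psi\rangle-\langle(\partial_r-\kappa)\phi,Rv\psi\rangle-\langle\phi,Rv\psi\rangle^2 .
\end{equation}

\section{Uniform Estimates}\label{sec3}
In this section $t\ge t_0$ with $t_0$ large, $z,z'\in\Omega$, and function norms are those of $L^2(\Omega)$. Let $d_0\le1$ be a positive constant smaller than a tenth of every gap $p_{j+1}-p_j$. We will use the partial fraction expansion
\begin{equation}\label{pf}
\Psi^*(k;Z)\Psi(k;z)=e^{S_z(k)}\Bigl(1+\sum_i\frac{m_i}{k-p_i}\Bigr),\qquad|m_i|+|\partial_rm_i|\lesssim\pi_Z(I\ni i).
\end{equation}
The integrand of $\phi$ has the same form, with $e^{-S_z(l)}$ and with $\pi_Z(I\not\ni i)$ in the bound.

\subsection{The Dispersive Region}
\begin{proposition}[\textbf{Dispersive Bounds}]\label{disp}
On $\DD_1$ we have $\|g^{-1}Kg\|_2\lesssim1$ and
\[
\|g^{-1}(\partial_r+\xi)^i\psi\|\ \|g(\partial_r-\xi)^j\phi\|\lesssim t^{-1/3}\qquad\text{for }i+j\le1 .
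\]
\end{proposition}

\begin{proof}
We ignore the null set on which $y=y'$ or one of $\xi_z,\xi_{z'}$ is a pole. Take $c$ just to the right of $\xi_z$ and $c'$ just to the left of $\xi_{z'}$, with no pole in between. Then $c>c'$ exactly when $y<y'$.

Write $1/(k-p)=\pm\int_0^\infty e^{\mp(k-p)\lambda}d\lambda$. After conjugation by $g$, inserting this factor in an integral acts as the operator
\[
(\mathcal I_pf)(q)=\pm\int_0^\infty e^{-|\xi_z-p|\lambda}f(q\pm\lambda)\,d\lambda,\qquad\pm=\operatorname{sgn}(\xi_z-p).
\]
The factor $1/(l-p)$ acts in the same way on $q'$, with the direction reversed. By the second mean value theorem,
\begin{equation}\label{mvt}
|\mathcal I_pf|\le\sup_Q\Bigl|\int_Qf\Bigr|,
\end{equation}
where $Q$ ranges over bounded intervals. Call a pole \emph{near} if $|p-\xi|<d_0$ and \emph{far} otherwise. At most one pole is near.

\emph{The kernel.} The integrand of $K_1$ is that of $K^0$ multiplied by an average of the functions
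\[
\frac{P_J(k)}{P_I(k)}\cdot\frac{P_I(l)}{P_{J'}(l)}
\]
over bases $I,J,J'$. The first factor has poles only in $I$, and the second only outside $I$. So $K_1$ is a combination, with bounded coefficients, of $K^0$, of $K^0$ with one operator $\mathcal I_p$ applied, and of $K^0$ with $\mathcal I_p$ applied in $q$ and $\mathcal I_{p'}$ in $q'$, where $p\ne p'$. The first term is bounded in Hilbert--Schmidt norm by Lem.~\ref{airylem}(i). The second is bounded pointwise by \eqref{mvt} and Lem.~\ref{airylem}(ii). So is the third, because one of $p,p'$ is far and its operator has an integrable kernel.

If $|\xi|\ge L$, all the poles lie on the same side of both lines. Then $K_2,\dots,K_5$ vanish. Suppose instead that $|\xi|<L$, so that $q_z=t\mu+O(1)\le3t^{1/3}$. By \eqref{phase},
\begin{equation}\label{small}
e^{S_z(p)}\lesssim g(z)\quad\text{for }p<\xi_z,\qquad\qquad e^{-S_{z'}(p)}\lesssim1/g(z')\quad\text{for }p>\xi_{z'} .
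\end{equation}
Use Lem.~\ref{residue}(iii) to sum over the complements of $T$ and $T'$. The single integrals in $K_2$ and $K_3$ involve only simple poles, and are controlled by \eqref{mvt} and Lem.~\ref{airylem}(iii). With \eqref{sizes} and \eqref{small}, this shows that $K_2$, $K_3$ and $K_4-K_5$ are $O(g(z)/g(z'))$.

For $y<y'$ there remains $K_5$, which is $O(1)$. Since $\partial_s\log g=\xi_z=O(1)$ and $\partial_y\log g=\xi_z^2+q_z/t\le C$, we have $g(z)/g(z')\gtrsim1$ in this case. This proves the bound on $K$.

\emph{The rank-one factors.} Move the contour of $\psi$ to $c$ and use that the residues add up to zero. By \eqref{pf},
\begin{align*}
g^{-1}\psi&=\sa(q_z)+\sum_im_iJ_i,\\
g^{-1}(\partial_r+\xi)\psi&=\sa'(q_z)+O(1)\,\sa(q_z)+\sum_i\bigl(\partial_rm_i+(\xi-p_i)m_i\bigr)J_i,
\end{align*}
where
\[
J_i=(\mathcal I_{p_i}\sa)(q_z)-1_{|\xi|<L}\,1_{p_i<\xi_z}\,e^{S_z(p_i)}/g(z).
\]
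Put $\Lambda=1+t^{-1/3}\sup_\Omega|q_z|$ and
\[
\epsilon_0=t^{-1/3}\Lambda^{-1/4},\qquad\epsilon_1=t^{-2/3}\Lambda^{1/4},\qquad\epsilon_2=\min(1,t^{1/6}\Lambda^{-1/4}).
\]
On $\Omega$, the function $t^{-1/3}q_z$ is within $O(1)$ of an affine function $\mathfrak l$, and $\int_\Omega(1+|\mathfrak l|)^{-1/2}\lesssim(1+\sup_\Omega|\mathfrak l|)^{-1/2}$ for every affine $\mathfrak l$. So \eqref{aibounds} gives
\[
\|\sa(q_z+\lambda)\|\lesssim\epsilon_0(1+|\lambda|)^{1/4},\qquad\|\sa'(q_z)\|\lesssim\epsilon_1 .
\]
For a far pole it follows that $(1+|\xi-p_i|)\|J_i\|\lesssim\epsilon_0$. Here the residue term is $O(e^{-\gamma(t+|q_z|)})$ for some $\gamma>0$, by \eqref{phase}.

For a near pole, $\|J_i\|\lesssim1$ by \eqref{mvt} and \eqref{small}. If moreover $\Lambda$ is large, then $q_z<0$ and $|q_z|\asymp t^{1/3}\Lambda$ on $\Omega$. Splitting $\mathcal I_{p_i}$ at $\lambda=|q_z|/2$ and using Lem.~\ref{airylem}(iii), we get
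\[
|J_i|\lesssim\Lambda^{-3/4}+e^{-|\xi_z-p_i||q_z|/2}.
\]
As $\partial_y\xi_z=-1/t$, the last term has norm $O(t^{1/3}\Lambda^{-1/2})$. In all cases, then, $\|J_i\|\lesssim\epsilon_2$.

Let $\pi_*=\pi_Z(I\ni i)$ and $\pi_*'=1-\pi_*$ if $p_i$ is a near pole, and let both be zero if there is none. We have shown that
\[
\|g^{-1}\psi\|\lesssim\epsilon_0+\pi_*\epsilon_2,\qquad\|g^{-1}(\partial_r+\xi)\psi\|\lesssim\epsilon_0+\epsilon_1+\pi_*\epsilon_2 .
\]
The same argument gives these bounds for $g\phi$ and $g(\partial_r-\xi)\phi$, with $\pi_*'$ in place of $\pi_*$.

If there is a near pole, then $\mu\le2t^{-2/3}$. Since $S'(k)=t((k-\xi)^2-\mu)$, we get $S(p_{j+1})-S(p_j)\gtrsim t$ for all $j$. By Gale's theorem one basis then carries all but an exponentially small part of $\pi_Z$, so $\pi_*\pi_*'$ is exponentially small in $t$. The proposition follows from $\epsilon_0\epsilon_1=t^{-1}$, $\epsilon_1\epsilon_2\le t^{-1/2}$ and $\epsilon_0(\epsilon_0+\epsilon_2)\lesssim t^{-1/3}$.
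\end{proof}

\subsection{The Soliton Region}\label{solreg}
Let $Z\in\DD_2$. Here individual residues can be exponentially large, and we must exhibit cancellations. Put
\[
\ell=\min(\sqrt\mu,\,2L+2),\qquad k_\pm=\xi\pm\ell,\qquad T=\{i:p_i>k_+\},\qquad T'=\{j:p_j<k_-\}.
\]
If $\ell=\sqrt\mu$, then $k_\pm$ are the critical points of $S$. Otherwise $T=T'=\emptyset$, and all poles are at distance at least $1$ from $k_\pm$. In both cases $S$ decreases on $[k_-,k_+]$. It increases on $(-\infty,k_-]$ if $T'\neq\emptyset$, and on $[k_+,\infty)$ if $T\neq\emptyset$.

Let $I_*$ be a basis minimizing $\sum_{i\in I}S(p_i)$. For $m\in I_*$, let $\alpha^{(m)}\in\row A$ be the vector that agrees with $\delta_m$ on $I_*$. For $j\notin I_*$, let $\beta^{(j)}\in\ker A$ be the vector that agrees with $\delta_j$ off $I_*$. Their supports are a cocircuit $D_m$ and a circuit $C_j$. By minimality of $I_*$,
\begin{equation}\label{greedy}
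S(p_i)\ge S(p_m)\quad(i\in D_m),\qquad\qquad S(p_i)\le S(p_j)\quad(i\in C_j).
\end{equation}
Let $I_+$ be the set of $m$ for which $D_m$ meets both $T$ and its complement. Let $I_-$ be the set of $j$ for which $C_j$ meets both $T'$ and its complement. If $\alpha\in\row A$ and $\beta\in\ker A$, expanding in these vectors and using orthogonality gives
\begin{equation}\label{cancel}
\sum_{i\in T}\alpha_i\beta_i=\sum_{m\in I_+}\alpha_m\sum_{i\in T}\alpha^{(m)}_i\beta_i,\qquad\sum_{i\in T'}\alpha_i\beta_i=\sum_{j\in I_-}\beta_j\sum_{i\in T'}\alpha_i\beta^{(j)}_i .
\end{equation}
Define the two levels
\[
\sigma_+=\max\bigl(\{S(k_+)\}\cup\{S(p_m):m\in I_+\}\bigr),\qquad\sigma_-=\min\bigl(\{S(k_-)\}\cup\{S(p_j):j\in I_-\}\bigr).
\]

\begin{lemma}[\textbf{Level Inequality}]\label{level}
$\sigma_+\le\sigma_-$.
\end{lemma}

\begin{remark}
The proof uses the fact that a circuit and a cocircuit of a totally nonnegative matrix cannot interlace if they are disjoint. This is due to da Silva; see \cite{ARW17}. We include the short argument.
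\end{remark}

\begin{proof}
We have $S(k_+)\le S(k_-)$. Every pole outside $T$ has $S\le S(k_-)$, and every pole outside $T'$ has $S\ge S(k_+)$. By \eqref{greedy}, $S(p_m)\le S(k_-)$ for $m\in I_+$, and $S(p_j)\ge S(k_+)$ for $j\in I_-$.

It remains to exclude $S(p_m)>S(p_j)$ with $m\in I_+$ and $j\in I_-$. If this held, $S$ would be strictly larger on $D_m$ than on $C_j$, and these sets would be disjoint. Choose
\[
i_1\in C_j\cap T',\qquad i_2\in D_m\setminus T,\qquad i_3\in C_j\setminus T',\qquad i_4\in D_m\cap T .
\]
The monotonicity of $S$ on $(-\infty,k_-]$, $[k_-,k_+]$ and $[k_+,\infty)$ forces, respectively, $i_1<i_2$, $i_2<i_3$ and $i_3<i_4$.

The columns outside $D_m$ span a hyperplane that contains no column of $D_m$. Extend the independent set $C_j\setminus i_3$ to a basis $J\cup i_1$ of this hyperplane, using columns outside $D_m$. Then $J\cup i_3$ is also a basis of it. Hence the four minors on the right of the Pl\"ucker relation
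\[
\Delta_{Ji_1i_3}\Delta_{Ji_2i_4}=\Delta_{Ji_1i_2}\Delta_{Ji_3i_4}+\Delta_{Ji_1i_4}\Delta_{Ji_2i_3}
\]
are nonzero, and so positive. The left side vanishes because $J\cup\{i_1,i_3\}$ contains $C_j$. This is a contradiction.
\end{proof}

Next we fix the contours. Let $\omega=(t\ell)^{-1/2}$, so that $\omega\le\ell$ and $\omega\le t^{-1/3}$. Take $c=k_+$, unless there is a pole within $\omega$ of $k_+$, in which case we move $c$ by $\omega/2$ away from that pole without changing $T$. Choose $c'$ near $k_-$ in the same way. Both lines are at distance at least $\omega/2$ from the poles, and $c-c'\ge\ell$. By \eqref{phase},
\begin{equation}\label{gauss}
|e^{S(c+i\eta)}|\lesssim e^{S(k_+)-\eta^2/2\omega^2},\qquad|e^{-S(c'+i\eta)}|\lesssim e^{-S(k_-)-\eta^2/2\omega^2}.
\end{equation}
On these lines $|E_k(z)|^{\pm1}\lesssim e^{C\eta^2}$, which is absorbed by the Gaussian. So an integral over $(c)$ whose rational factor has only simple poles is $O(e^{S(k_+)})$: the width $\omega$ compensates the factor $1/\omega$. The same holds for $(c')$.

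\begin{proposition}[\textbf{Soliton Bounds}]\label{sol}
On $\DD_2$ we have, uniformly on $\Omega$,
\[
|\psi|+|\partial_r\psi|\lesssim e^{\sigma_+},\qquad|\phi|+|\partial_r\phi|\lesssim e^{-\sigma_-},\qquad|K^+|\lesssim1 .
\]
\end{proposition}

\begin{proof}
Recall that $E_{p_i}(Z)=e^{-S(p_i)}$, and that $\alpha(z)$ and $\beta(z)$ are bounded on $\Omega$. We have
\begin{equation}\label{psisplit}
\psi_Z(z)=\int_{(c)}\Psi^*(k;Z)\Psi(k;z)\,dk+\sum_{i\in T}\alpha_i(Z)\beta_i(z).
\end{equation}
The integral is $O(e^{S(k_+)})$, and the sum is $O(e^{\sigma_+})$ by \eqref{sizes} and \eqref{cancel}. The vector $\partial_r\alpha$ also lies in $\row A$ and obeys \eqref{sizes}, so the same argument applies to $\partial_r\psi$. The bounds on $\phi$ are symmetric.

For $K^+$ we use Lem.~\ref{residue}(i). In $K_1$, the rational factor in front of $1/(k-l)$ is $O(\omega^{-2})$. If $\ell<d_0$, it is $O(\omega^{-1})$, because only one pole is then close to the two lines, and for each $I$ it is a pole in only one of the variables. As $|k-l|\ge\ell\ge\omega$, in both cases $|K_1|\lesssim e^{S(k_+)-S(k_-)}$.

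Applying \eqref{cancel} to $(\Pi_i(l))_i\in\row A$ and to $(\CC(k,p_j))_j\in\ker A$ gives
\[
|K_2|\lesssim e^{\sigma_+-S(k_-)},\qquad|K_3|\lesssim e^{S(k_+)-\sigma_-}.
\]
For $K_4$, let $\Pi^*$ be the matrix whose $m$-th row is $\alpha^{(m)}$ for $m\in I_*$, with the other rows zero. Then $A\Pi^*=A$. So $\Pi-\Pi^*$ has rows in $\row A$ and columns in $\ker A$, and therefore
\[
\Pi_{ab}=\Pi^*_{ab}+\sum_{j\notin I_*}\sum_{m\in I_*}\beta^{(j)}_a\,\Pi_{jm}\,\alpha^{(m)}_b .
\]
The matrix $\Pi^*$ contributes $O(1)$ to $K_4$. By orthogonality, the sum contributes only through $m\in I_+$ and $j\in I_-$, for which $|\Pi_{jm}|\lesssim e^{\sigma_+-\sigma_-}$. Lem.~\ref{level} completes the proof.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{bounds}]
On $\DD_1$, conjugate by $g$ and take $\kappa=\xi$ in \eqref{second}. On $\DD_2$, take $\kappa=0$ and do not conjugate. In both cases $\|vK\|_2\lesssim\|v\|$, by Props.~\ref{disp} and \ref{sol} and because $G$ is Hilbert--Schmidt on $\Omega$. Since $\dett(I+vK)\ge1$, \eqref{carleman} gives $\|R\|\lesssim e^{C\|v\|^2}$. Now insert the bounds on $\psi$ and $\phi$ in \eqref{second}, using Lem.~\ref{level} on $\DD_2$.
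\end{proof}

In the same way, \eqref{F} and \eqref{carleman} show that for $t\ge t_0$,
\begin{equation}\label{twosided}
|\log F|\le\Theta/2\qquad\text{on }\DD_2 .
\end{equation}

\section{Long-Time Limits}\label{sec4}
\begin{proof}[Proof of Thm.\ \ref{main}]
It suffices to show that every sequence $Z_n$ with $t_n\to\infty$ has a subsequence along which $u-u_{A^\theta}\to0$ uniformly on the ball of radius $\rho$ about $Z_n$, for some admissible $\theta$. By Thm.~\ref{bounds}, $\theta=0$ works if these balls lie in $\DD_1$. So we may assume that $|\xi|\le L+\frac12$ and $\mu\ge\frac32t^{-2/3}$ at $Z_n$. Then $Z_n+\zeta\in\DD_2$ for large $n$, locally uniformly in $\zeta=(0,x',r')$.

We use the notation of Sec.~\ref{solreg} at the point $Z_n$, writing $S_n$ for $S$ and $\sigma_n$ for $\sigma_+$. We pass to subsequences freely, and take $I_*$, $T$, $T'$ to be independent of $n$.

\emph{Step 1: The limiting soliton.} We may assume that the row spaces of $A\operatorname{diag}(e^{-S_n(p_j)})$ converge to that of a totally nonnegative matrix $B$. Then, locally uniformly in $\zeta$ and with all derivatives,
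\[
e^{-S_n(p_i)}\alpha_i(Z_n+\zeta)\to\alpha_i^B(\zeta),\qquad e^{S_n(p_j)}\beta_j(Z_n+\zeta)\to\beta_j^B(\zeta),\qquad u_{A^\theta}(Z_n+\zeta)\to u_{B^\theta}(\zeta).
\]
We may also assume that each $S_n(p_i)-\sigma_n$ converges in $[-\infty,\infty]$. Let $\Sigma$ be the set of $i$ for which the limit is finite. The third divided differences of $S_n$ equal $t_n/3$, so $|\Sigma|\le3$.

If $I$ is a basis of $B$, then $\sum_IS_n-\sum_{I_*}S_n$ is bounded. By Gale's theorem, the sorted values of $S_n$ on $I$ and on $I_*$ then differ by bounded amounts. Hence $|I\cap\Sigma|=d$ is the same for all bases of $B$. After row operations, $B=B'\oplus B''$, where $B'$ has rank $d$ and is supported on the columns $\Sigma$, and $B''$ is supported on the remaining columns.

\emph{Step 2: The rank-one factors.} We claim that there are $f_i,h_j\in L^2(\Omega)$ such that
\begin{equation}\label{limits}
e^{-\sigma_n}\psi_{Z_n+\zeta}\to\sum_{i\in\Sigma}\alpha_i^B(\zeta)f_i,\qquad e^{\sigma_n}\phi_{Z_n+\zeta}\to\sum_{j\in\Sigma}\beta_j^B(\zeta)h_j,
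\end{equation}
locally uniformly in $\zeta$, together with the first derivatives in $r'$.

Use \eqref{psisplit} at $Z_n+\zeta$, with the contour chosen at $Z_n$. By \eqref{cancel}, the sum over $T$ is a combination of the $\alpha_m(Z_n+\zeta)$, $m\in I_+$, whose coefficients are fixed functions of $z$. After multiplication by $e^{-\sigma_n}$, only the terms with $m\in\Sigma$ survive, and they have the stated form.

In the integral, use \eqref{pf}, and write the exponential as $e^{S_n(k)}E_k(z)/E_k(\zeta)$. In the $i$-th term, replace $E_k(z)/E_k(\zeta)$ by its value at $p_i$. By \eqref{gauss}, the integral equals
\[
\sum_ie^{-S_n(p_i)}\alpha_i(Z_n+\zeta)\,\beta_i(z)\int_{(c)}\frac{e^{S_n(k)}}{k-p_i}\,dk+O(\omega\,e^{S_n(k_+)}).
\]
The error is $o(e^{\sigma_n})$, and the scalar integral is $O(e^{S_n(k_+)}\omega/|c-p_i|)$. So the $i$-th term survives only if $\sigma_n-S_n(k_+)$ is bounded and $|c-p_i|=O(\omega)$. In that case $S_n(p_i)=S_n(k_+)+O(1)$, so $i\in\Sigma$. This proves the first limit.

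If $\sigma_--\sigma_n\to\infty$, the second limit is zero by Prop.~\ref{sol}. Otherwise $\sigma_--\sigma_n$ is bounded, by Lem.~\ref{level}, and the same argument applies. Differentiation in $r'$ only brings down a factor $k$ or $l$, or differentiates the bounded coefficients, and does not affect the estimates.

\emph{Step 3: A finite determinant.} Insert \eqref{limits} into \eqref{Kflow}, and compare with the flows \eqref{Piflow} for $B$. Integrating in $\zeta$ gives, in trace norm,
\[
K_{Z_n+\zeta}-K_{Z_n}\to-\sum_{i,j\in\Sigma}\bigl(\Pi^B_{ji}(\zeta)-\Pi^B_{ji}(0)\bigr)f_i\otimes h_j .
\]
The operators $R_{Z_n}$ are uniformly bounded, so we may assume that $-\langle h_j,R_{Z_n}vf_i\rangle\to Y_{ij}$ for $i,j\in\Sigma$. Set the other entries of $Y$ to zero. By \eqref{incr},
\[
\frac{F(Z_n+\zeta)}{F(Z_n)}\to F_\infty(\zeta)=\det\bigl(I+(\Pi^B(\zeta)-\Pi^B(0))Y\bigr),
\]
locally uniformly and with two derivatives in $r'$. By \eqref{twosided},
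\begin{equation}\label{liouville}
e^{-\Theta}\le F_\infty(\zeta)\le e^{\Theta}\qquad\text{for all }\zeta .
\end{equation}
By the Laplace expansion, there are exponential sums $\tau^J$, indexed by the $d$-subsets $J$ of $\Sigma$, such that
\[
\tau_{\tilde B\oplus B''}=\sum_J\Delta_J(\tilde B)\,\tau^J
\]
for every $d\times|\Sigma|$ matrix $\tilde B$. The terms of $\tau^J$ are nonzero multiples of $\prod_{i\in J\cup I''}E_{p_i}$, one for each basis $I''$ of $B''$.

Suppose first that $I-\Pi^B(0)Y$ is invertible. Then $Y'=Y(I-\Pi^B(0)Y)^{-1}$ is supported on $\Sigma\times\Sigma$, and by Lem.~\ref{sato}(ii), $\tau_BF_\infty$ is a constant multiple of $\tau_{B(I+Y')}$. Hence
\begin{equation}\label{span}
\tau_BF_\infty=\sum_J\lambda_J\,\tau^J
\end{equation}
for some real $\lambda_J$. The span of the $\tau^J$ is closed, so \eqref{span} holds for every $Y$ supported on $\Sigma\times\Sigma$, by continuity.

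\emph{Step 4: The phases.} If $d=0$ or $d=|\Sigma|$, there is only one $J$. Then $F_\infty$ is constant and we take $\theta=0$. Otherwise, each $J$ is a single index or the complement of a single index.

Along the line $r'=-2p_ix'$ we have $\log E_p(\zeta)=x'((p-p_i)^2-p_i^2)$. So $E_{p_i}$ is exponentially larger than all other $E_{p_j}$ in one direction, and exponentially smaller in the other. Perturb this direction slightly, so that all the $E_{p_j}$ have distinct growth rates and hence a single basis of $B''$ dominates. In this way we find, for each $J$, a ray along which $\tau^J$ dominates all the other $\tau^{J'}$.

Let $\zeta\to\infty$ along this ray in \eqref{span}, and use \eqref{liouville}. If $\Delta_J(B')=0$, we get $\lambda_J=0$. Otherwise
\[
\lambda_J=e^{\vartheta_J}\Delta_J(B')\qquad\text{with }|\vartheta_J|\le\Theta .
\]
Put $\vartheta_J=0$ in the first case. For $i\in\Sigma$, set $\theta_i=\vartheta_{\{i\}}$ if $d=1$ and $\theta_i=-\vartheta_{\Sigma\setminus i}$ if $d=2$. Set $\theta_i=0$ for $i\notin\Sigma$. Then $\tau_BF_\infty$ is a constant multiple of $\tau_{B^\theta}$. Therefore, locally uniformly,
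\[
u(Z_n+\zeta)\to u_B(\zeta)+2\partial_{r'}^2\log F_\infty(\zeta)=u_{B^\theta}(\zeta).
\]
Since $u_{A^\theta}(Z_n+\zeta)$ has the same limit, the proof is complete.
\end{proof}

\begin{example}[\textbf{A Single Line}]
The phase shifts cannot be omitted. Let $A=(1\ \ 1)$, and follow the crest $S(p_1)=S(p_2)$ along a ray on which $p_1<k_-<k_+<p_2$. There $K_1$, $K_2$ and $K_3$ are exponentially small, and $K_4=\pi_Z(\{1\})\,\beta_2\otimes\alpha_1$. Since $\alpha_1\beta_2=u_A/(2(p_2-p_1))$, we may take $\theta_2=0$ and
\[
e^{\theta_1}=1+\langle\alpha_1,(I-vG)^{-1}v\beta_2\rangle=1+\frac1{2(p_2-p_1)}\int_\Omega u_A(0)\,v+O(\|v\|^2).
\]
This is an exact expression, valid for $v$ of any size, for the kind of shift studied in \cite{Miz19}.
\end{example}

\appendix
\section{Regularized Determinants and Airy Estimates}\label{appA}
For Hilbert--Schmidt operators $B,B'$ we have (see \cite{Sim05,GGK00})
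\begin{gather}
\dett\bigl((I+B)(I+B')\bigr)=\dett(I+B)\,\dett(I+B')\,e^{-\tr BB'},\label{mult}\\
|\dett(I+B)|\le e^{\|B\|_2^2/2},\qquad|\dett(I+B)|\,\|(I+B)^{-1}\|\le e^{(1+\|B\|_2^2)/2}.\label{carleman}
\end{gather}
Also $\dett(I+B)=\det(I+B)e^{-\tr B}$ if $B$ is trace class, and $\dett(I+B)=1$ if $B$ is a Volterra operator such as $-vG$. We use the classical bounds
\begin{equation}\label{aibounds}
|\Ai(x)|\lesssim(1+|x|)^{-1/4},\qquad|\Ai'(x)|\lesssim(1+|x|)^{1/4},\qquad\Bigl|\int_{-\infty}^x\Ai\Bigr|\lesssim(1+x_-)^{-3/4}.
\end{equation}

\begin{lemma}[\textbf{Airy Estimates}]\label{airylem}
The following hold with absolute constants, for every $t>0$ and every bounded interval $Q$.
\begin{enumerate}[(i)]
\item $\|1_Qe^{-\lambda|\sH|}\|_2^2\lesssim|Q|\lambda^{-1/2}$ for $\lambda>0$.
\item The integral of the right side of \eqref{airy} over $q_z\in Q$, or over $q_{z'}\in Q$, is $O(1)$.
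\item $|\int_Q\sa|\lesssim1$, and $|\int_Q\sa|\lesssim(t^{-1/3}\varrho)^{-3/4}$ if $Q\subset(-\infty,-\varrho]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (iii) is contained in \eqref{aibounds}. For (i), the squared norm is $\int_Q\int_\R e^{-2\lambda|\nu|/t}\sa(q+\nu)^2\,d\nu\,dq$, and $\sa(q)^2\lesssim(t|q|)^{-1/2}$.

For (ii) we may rescale to $t=1$. Let
\[
K_{\Ai}(a,b)=\int_0^\infty\Ai(a+\lambda)\Ai(b+\lambda)\,d\lambda=\frac{\Ai(a)\Ai'(b)-\Ai'(a)\Ai(b)}{a-b}.
\]
Integrating by parts, with $\nu=|y-y'|$, the kernel equals
\[
K_{\Ai}(q,q')-\int_0^\infty\nu e^{-\nu\lambda}K_{\Ai}(q\pm\lambda,q'\pm\lambda)\,d\lambda .
\]
So it suffices to bound $\int_QK_{\Ai}(a,b)\,da$ uniformly in $Q$ and $b$.

Put $n=\max(1,\sqrt{b_-})$. Where $|a-b|\le1/n$, we have $|K_{\Ai}|\lesssim n$, and the contribution is $O(1)$. Elsewhere we apply the second mean value theorem to the monotone factor $1/(a-b)$, using $|\Ai(b)|\lesssim n^{-1/2}$ and $|\Ai'(b)|\lesssim n^{1/2}$. Where $1/n\le|a-b|\le n^2/2$, this factor is at most $n$, and the integrals of $\Ai$ and $\Ai'$ over subintervals are $O(n^{-3/2})$ and $O(n^{-1/2})$. Where $|a-b|\ge n^2/2$, the factor is $O(n^{-2})$ and these integrals are $O(1)$. Each contribution is therefore $O(1)$.
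\end{proof}

\end{document}
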